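\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{defin*}{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title{KMS states of unitary groups of C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital C*-algebra of real rank zero without finite-dimensional representations. For every flow on $A$, we determine the KMS states of the Banach--Lie group $U_0(A)$, with no assumption on their type. The factorial ones are the finite products of factorial KMS states of $A$ at $\beta$ and complex conjugates of such states at $-\beta$. For states of type I, Schur functions take the place of powers. The main step is a classification of all strongly continuous unitary representations of $U_0(A)$: each is a direct sum of tensor representations. This carries the theorems of Kirillov, Olshanski and Pickrell from $B(\cH)$ to a class containing UHF algebras, Cuntz algebras and all factors of type II and III.
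\end{abstract}
\tableofcontents

\section*{Notation and definitions}
\begin{itemize}
\item $A$ is a unital C*-algebra without non-zero finite-dimensional representations. It has \emph{real rank zero}, i.e. every self-adjoint element is a limit of self-adjoint elements with finite spectrum. We write $G=U_0(A)$ for the identity component of its unitary group, with the norm topology.
\item $M$ is a von Neumann algebra without finite type I summand. This is a special case of an algebra $A$, and the bidual $A^{**}$ is always of this kind. For every $n$ one has $M\cong M_n(B)$, where $B$ again has no finite type I summand. The $\sigma$-strong topology on $A$ is the one induced by $A^{**}$.
\item A \emph{representation} of $G$ is a strongly continuous unitary representation $(\pi,\cH)$ on an arbitrary Hilbert space. It is \emph{bounded} if it is norm continuous. In that case $\pi(e^{ih})=e^{i\rho(h)}$ for $h=h^*$, where $\rho:A\to B(\cH)$ is a bounded linear map preserving commutators and adjoints. The von Neumann algebra generated by the universal representation of $G$ is $W^*(G)$.
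\item A \emph{flow} is a one-parameter group $\alpha$ of *-automorphisms with norm continuous orbits. A flow on $A$ restricts to $G$, and we put $G^\flat=G\rtimes_\alpha\R$.
\item A \emph{state} of $G$ is a continuous positive definite function $\varphi$ with $\varphi(1)=1$. For $\beta>0$, it is an \emph{$(\alpha,\beta)$-KMS state} if each function $t\mapsto\varphi(u\alpha_t(v))$ has a bounded continuous extension to $0\le\operatorname{Im}t\le\beta$, holomorphic inside, with value $\varphi(\alpha_t(v)u)$ at $t+i\beta$. Factoriality and type of a state refer to the von Neumann algebra of its GNS-representation $\pi_\varphi$.
\item The labels (Q1)--(Q7) refer to known results stated in Subsection \ref{quoted}.
\end{itemize}

\section*{Introduction}
In \cite{Si23}, Simon classified the factorial type I KMS states of finite-dimensional Lie groups as Gibbs states of highest weight representations. He pointed to infinite-dimensional groups as the natural setting for the other types, and asked whether every KMS state of a group $G$ extends to $G^\flat$. Families of KMS states of infinite-dimensional groups were constructed by Str\u atil\u a and Voiculescu \cite{SV78} and by Niestijl \cite{Ni22}. A classification is harder. There is no Haar measure, and the dynamics need not preserve any useful finite-dimensional subgroup.

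We solve the classification problem for the groups $G=U_0(A)$ and all flows on $A$. The algebras covered include those of infinite quantum spin systems, the CAR algebra, the irrational rotation algebras, the unital purely infinite simple algebras, and all infinite-dimensional factors. Neither separability nor nuclearity is needed.

A $\beta$-KMS state of $A$ restricts to an $(\alpha,\beta)$-KMS state of $G$. So does the complex conjugate of a $(-\beta)$-KMS state. One can multiply such functions, and in type I one can also apply Schur functors.

\begin{defin*}
Let $\psi$ be a factor state of $A$. If $\psi$ is not of type I, a \emph{label} for $\psi$ is an integer $\lambda\ge1$, and $\psi^\lambda(u):=\psi(u)^\lambda$. If $\psi$ is of type I, write $\psi=\tr(D\kappa(\cdot))$ with $\kappa$ irreducible and $D$ a density operator. A label is then a non-empty partition $\lambda$, and
\[
\psi^\lambda(u):=\frac{\tr\mathbb S_\lambda(D\kappa(u))}{\tr\mathbb S_\lambda(D)},\qquad u\in G,
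\]
where $\mathbb S_\lambda$ is the Schur functor.
\end{defin*}

\begin{thmA}
Let $\alpha$ be a flow on $A$ and $\beta>0$. The factorial, equivalently extremal, $(\alpha,\beta)$-KMS states of $U_0(A)$ are exactly the functions
\[
\varphi(u)=\prod_{j=1}^r\psi_j^{\lambda_j}(u)\prod_{k=1}^{r'}\overline{\chi_k^{\mu_k}(u)},\qquad r,r'\ge0.
\]
Here the $\psi_j$ are distinct factorial $(\alpha,\beta)$-KMS states of $A$, the $\chi_k$ are distinct factorial $(\alpha,-\beta)$-KMS states of $A$, and $\lambda_j,\mu_k$ are labels. These data are unique up to order. The state $\varphi$ is of type I if all $\psi_j,\chi_k$ are, of type III if one of them is, and of type II otherwise.
\end{thmA}

Theorem \ref{reduction} describes the non-factorial KMS states as well. Both results rest on a description of all representations of $G$.

\begin{defin*}
For $p,q\ge0$, let $\cT=\cT_{p,q}=A^{\otimes p}\otimes(A^{\rm op})^{\otimes q}$ be the maximal tensor product. Its legs are commuting unital *-homomorphisms $\theta_j:A\to\cT$, for $j\in I^+=\{1,\dots,p\}$, and *-antihomomorphisms $\theta_k$, for $k\in I^-=\{p+1,\dots,p+q\}$. The group $\Sigma=S_p\times S_q$ permutes the legs. Put
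\[
\cD=\cD_{p,q}=\cT\rtimes\Sigma,\qquad s=\frac1{|\Sigma|}\sum_{\sigma\in\Sigma}\sigma,\qquad
\gamma(u)=\gamma_{p,q}(u)=\prod_{j\in I^+}\theta_j(u)\prod_{k\in I^-}\theta_k(u^*).
\]
For $j\in I^+$ and $k\in I^-$, let $\Pi_{jk}\in\cT^{**}\subseteq\cD^{**}$ be the largest projection with $\theta_j(x)\Pi_{jk}=\theta_k(x)\Pi_{jk}$ for all $x\in A$. Then
\[
z=z_{p,q}=s\Big(1-\bigvee_{j,k}\Pi_{jk}\Big)
\]
is a projection commuting with $\gamma(G)$. It selects the symmetric traceless tensors. A \emph{tensor representation of degree $(p,q)$} is one equivalent to a subrepresentation of $\gamma$ on $z\cK$, for some representation $\cK$ of $\cD$. It is bounded, with $\rho=\sum_{I^+}\theta_j-\sum_{I^-}\theta_k$.
\end{defin*}

\begin{thmB}
Every representation of $U_0(A)$ is a direct sum of tensor representations. The map $u\mapsto(z_{p,q}\gamma_{p,q}(u))_{p,q}$ induces an isomorphism
\[
W^*(U_0(A))\cong\bigoplus_{p,q\ge0}z_{p,q}\,\cD_{p,q}^{**}\,z_{p,q},
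\]
and each $z_{p,q}$ has central support $1$.
\end{thmB}

We note some consequences.
\begin{itemize}
\item[(i)] Every factor representation of $U_0(A)$ is norm continuous. The irreducible representations correspond bijectively to those of the algebras $\cD_{p,q}$.
\item[(ii)] For the trivial flow, Theorem A identifies the extremal characters of $U_0(A)$ as the finite products of extremal traces of $A$ and their conjugates.
\item[(iii)] If $A$ has no factorial type I KMS states at $\pm\beta$, then the extremal KMS states of $G$ form a free commutative monoid. Its generators are the extremal KMS states of $A$ at $\beta$ and the conjugates of those at $-\beta$.
\item[(iv)] The state in Theorem A extends to a KMS state of $G^\flat$ if and only if no $\psi_j$ or $\chi_k$ is of type III (Subsection \ref{extension}).
\end{itemize}

The closest earlier work is the following. Kirillov \cite{Ki73} and Olshanski \cite{Ol78} classified the representations of $U(\cH)$ with the strong topology. Pickrell \cite{Pi88} treated its separable representations for the norm topology. Belti\c t\u a and Neeb \cite{BN12,BN16} studied Schur--Weyl and polynomial representations for general C*-algebras, and we use one of their results. Boyer \cite{Bo93} studied characters of the unitary group of the CAR algebra. Enomoto and Izumi \cite{EI16} classified the characters for unital simple AF algebras and for $\mathrm{II}_1$ factors, and the form of (ii) is due to them. We know of no earlier classification of all representations of $U(M)$ for a general factor $M$, or of KMS states for general flows.\\

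\noindent\textbf{Structure of this paper}:\\
Section \ref{sec1} proves Theorem B and involves no dynamics. Section \ref{sec2} derives Theorem A from it. Section \ref{sec3} discusses the extension problem and the hypothesis on $A$. The appendix contains the quoted results and two averaging lemmas.

\section{Representation theoretic aspects of unitary groups}\label{sec1}
We first show that, after passing to a subrepresentation, small corners of $A$ act by direct sums of bounded representations. We then determine the bounded representations. Finally, we assemble the Casimir operators of the small corners into one operator commuting with the whole group. Its spectral subspaces turn out to be bounded subrepresentations.

\subsection{Boundedness on small corners}
Fix a non-zero representation $(\pi,\cH)$ of $G$. For a projection $e\in A$, put $G_e=U_0(eAe)+(1-e)$. Let $\cH(e,R)$ be the set of vectors whose spectral measure for $t\mapsto\pi(e^{ith})$ is supported in $[-R\|h\|,R\|h\|]$, for every self-adjoint $h\in eAe$. This is a closed subspace, invariant under $\pi(G_e)$ and $\pi(G_e)'$. On it, $\|\pi(e^{ih})-1\|\le R\|h\|$. Hence
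\[
\cH(e):=\overline{\textstyle\bigcup_R\cH(e,R)}
\]
is a direct sum of bounded representations of $G_e$. As in Olshanski's theory \cite{Ol78}, we start from vectors fixed by a corner.

\begin{lem}\label{fixed}
There is an $m$ such that, for any orthogonal projections $f_1,\dots,f_m\in A$, one of the groups $G_{f_j}$ fixes a non-zero vector.
\end{lem}
\begin{proof}
Take a unit vector $v_0$ and an integer $N$ with $\|\pi(e^{ih})v_0-v_0\|\le\frac12$ for $\|h\|\le4/N$. Choose $m$ with $(1-\frac1{4N^2})^m<\frac14$, and suppose that no $G_{f_j}$ fixes a non-zero vector.

Given $v_{j-1}$, (Q7) and (Q1) provide a self-adjoint $h_j\in f_jAf_j$ with $\|h_j\|\le4$ and $\|\pi(e^{ih_j})v_{j-1}-v_{j-1}\|\ge\|v_{j-1}\|$. Then $e^{ih_j/N}$ moves $v_{j-1}$ by at least $\|v_{j-1}\|/N$. By the parallelogram law,
\[
v_j:=\tfrac12\big(v_{j-1}+\pi(e^{ih_j/N})v_{j-1}\big)\quad\text{satisfies}\quad\|v_j\|^2\le\big(1-\tfrac1{4N^2}\big)\|v_{j-1}\|^2.
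\]
Thus $\|v_m\|<\frac12$. But the $h_j$ are orthogonal, so $v_m$ is a convex combination of vectors $\pi(e^{ih})v_0$ with $\|h\|\le4/N$. This gives $\|v_m-v_0\|\le\frac12$, a contradiction.
\end{proof}

\begin{lem}\label{transfer}
If $e,f$ are orthogonal projections and $e\precsim f$, then $\cH(f)\subseteq\cH(e)$.
\end{lem}
\begin{proof}
Shrinking $f$ enlarges $\cH(f)$, so we may assume $(e+f)A(e+f)=M_2(B)$ with $e=e_{11}$ and $f=e_{22}$. The space $\cH_0=\cH(f,R)$ is invariant under the representation $\Delta(u)=\pi(\diag(u,u))$ of $U_0(B)$.

Choose $w_1,\dots,w_4\in U(2)$ such that the $w_ke_{22}w_k^*$ form a basis of the hermitian $2\times2$ matrices. Such $w_k$ exist arbitrarily close to $1$. By the inverse function theorem there are smooth real functions $g_k$ with $g_k(0)=0$ and
\[
\diag(e^{it},e^{it})=\prod_{k=1}^4w_k\diag(1,e^{ig_k(t)})w_k^*
\]
for small real $t$. We may substitute a small self-adjoint $h\in B$ for $t$. For $v\in\cH_0$ this gives
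\begin{equation}\label{eqtransfer}
\|\Delta(e^{ih})v-v\|\le2\sum_k\|\pi(w_k)v-v\|+R\sum_k\|g_k(h)\|\,\|v\|.
\end{equation}

Define $T\in B(\cH_0)$ by $\langle v,Tv\rangle=\sum_k\|\pi(w_k)v-v\|^2$. It commutes with $\Delta$, because the $\pi(w_k)$ do. So its spectral subspace $W$ for $[0,\frac1{64}]$ is $\Delta$-invariant. By \eqref{eqtransfer}, there is a $\delta>0$ with $\|\Delta(e^{ih})|_W-1\|\le1$ for $\|h\|\le\delta$. The generator of $t\mapsto\Delta(e^{ith})|_W$ therefore has norm at most $2\|h\|/\delta$. Now $\diag(e^{ith},1)$ is the product of the commuting one-parameter groups $\diag(e^{ith},e^{ith})$ and $\diag(1,e^{-ith})$. Hence $W\subseteq\cH(e,R+2/\delta)$.

As the $w_k$ tend to $1$, the operator $T$ tends strongly to $0$, and the projection onto $W$ tends strongly to the identity of $\cH_0$. Thus $\cH_0\subseteq\cH(e)$.
\end{proof}

Let $e_0,\dots,e_n$ be orthogonal projections with sum $1$. Put $e_J=\sum_{a\in J}e_a$ and $G_J=G_{e_J}$. For self-adjoint $y$, put $y_{aa}=e_aye_a$, and $y_{ab}=e_aye_b+e_bye_a$ if $a<b$.

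\begin{lem}\label{chart}
On some ball $\{h=h^*:\|h\|\le\delta\}$ there is a bounded map $h\mapsto y(h)=y(h)^*$ with $y(0)=0$ and $e^{ih}=\prod_{a\le b}\exp(iy(h)_{ab})$, the product being taken in a fixed order. It is continuous both for the norm and for the $\sigma$-strong topology. In particular, the groups $G_{\{a,b\}}$ generate $G$.
\end{lem}
\begin{proof}
The map $L(y)=-i\log\prod_{a\le b}\exp(iy_{ab})$ satisfies $L(0)=0$ and $L'(0)=\mathrm{id}$. So $y\mapsto y-L(y)$ is $\frac12$-Lipschitz on a ball of radius $2\delta$. Starting from $0$, the iteration $y\mapsto h+y-L(y)$ converges in norm, uniformly for $\|h\|\le\delta$, to a solution of $L(y)=h$. Each iterate is continuous in $h$ for both topologies, since multiplication is jointly continuous on bounded sets.
\end{proof}

We call $(e_0,\dots,e_n)$ an \emph{$n$-partition} if moreover $e_0\precsim e_1\sim\dots\sim e_n$. A finite-dimensional algebra whose simple summands have size at least $n^2$ contains one. By (Q2), so does $A$. The projections $e_1,\dots,e_n$ are then full.

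\begin{prop}\label{local}
For all large $n$ and every $n$-partition, there is a non-zero $G$-invariant closed subspace contained in $\cH(e_J)$ for all $J\subseteq\{0,\dots,n\}$ with $|J|\le3$.
\end{prop}
\begin{proof}
Let $n\ge\max(3m,9)$ and consider three-element subsets $J'$ of $\{1,\dots,n\}$. By Lemma \ref{transfer}, disjoint ones have the same space $\cH(e_{J'})$. Any two are disjoint from a third, so all these spaces coincide. Their common value $\cH'$ is non-zero by Lemma \ref{fixed}. Given $J$, choose $J'$ disjoint from it. Then $\cH'=\cH(e_{J'})$ is invariant under $G_J$, and it lies in $\cH(e_J)$ by Lemma \ref{transfer}. The groups $G_J$ generate $G$.
\end{proof}

\begin{prop}\label{bidual}
Every representation of $G$ extends to a $\sigma$-strongly continuous representation of $U(A^{**})$.
\end{prop}
\begin{proof}
By Kaplansky's theorem $G$ is dense in $U(A^{**})$, and $U(\cH)$ is complete for its two-sided uniformity. So it suffices to prove that $\pi$ is $\sigma$-strongly continuous at $1$. By Zorn's lemma and Proposition \ref{local}, we may assume $\cH=\cH(e_J)$ for $|J|\le3$.

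Let $u\to1$ $\sigma$-strongly along a net. By (Q1), we can correct $u$ by a factor tending to $1$ in norm so that it has finite spectrum. Then $u=e^{ih}$ with $\|h\|\le4$ and $h^2\le3|u-1|^2$, so $h\to0$ $\sigma$-strongly. After dividing $h$ by a fixed integer, Lemma \ref{chart} applies, and $y(h)_{ab}\to0$ $\sigma$-strongly. For $v\in\cH(e_{\{a,b\}},R)$, (Q3) gives
\[
\|\pi(\exp(iy(h)_{ab}))v-v\|\le\|\rho(y(h)_{ab})v\|\to0.
\]
Such vectors are dense. Hence every factor of $\pi(e^{ih})$ tends strongly to $1$.
\end{proof}

\subsection{Characterization of bounded representations}
In this subsection we recover the legs $\theta_j$ of a bounded representation from one weight space. This adapts the classical Schur functor; compare \cite{CP96} for loop algebras. We begin with a remark on the projection $z$.

\begin{lem}\label{full}
Let $f_1,\dots,f_{p+q}\in A$ be orthogonal projections and $f=\prod_j\theta_j(f_j)$. Then $zf=sf$ and $fsf=f/|\Sigma|$. Moreover, $s$ is full in $\cD$ and $z$ is full in $C^*(\cD,z)$.
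\end{lem}
\begin{proof}
We have $\theta_j(f_j)\theta_k(f_k)\Pi_{jk}=\theta_j(f_jf_k)\Pi_{jk}=0$, and $f\sigma f=0$ for $\sigma\ne1$. This proves the formulas. If the $f_j$ are chosen full in $A$, then $f$ is full in $\cT$, and the last assertion follows.
\end{proof}

Let $(\pi,\cH)$ be a non-zero bounded representation of $U(M)$ with $\|\rho\|\le R$. Write $M=M_n(B)$ with $n\ge2R+2$. Put $E_{ab}(x)=\rho(e_{ab}\otimes x)$ and $E_{ab}=E_{ab}(1)$, so that
\[
[E_{ab}(x),E_{cd}(y)]=\delta_{bc}E_{ad}(xy)-\delta_{da}E_{cb}(yx).
\]
The space $\cH$ is the sum of the weight spaces of $U(n)$. Every weight $\nu\in\Z^n$ satisfies $\|\nu\|_1\le R$, and $E_{ab}(x)$ shifts weights by $\eps_a-\eps_b$.

Take a weight of maximal $\ell^1$-norm. Let $p$ and $-q$ be the sums of its positive and negative entries. By $\mathfrak{sl}_2$-theory, we may move one unit from an entry of modulus at least $2$ to a zero entry and obtain another weight. Repeating this and permuting, we see that
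\[
\nu_{p,q}=(1^p,(-1)^q,0^{n-p-q})
\]
is a weight. Let $W$ be its weight space and $I^0=\{p+q+1,\dots,n\}$. For $j\in I^\pm$, put $\vartheta_j(x)=\pm E_{jj}(x)|_W$. These maps commute for different $j$. The group $\Sigma$ acts on $W$ by $\pi(w_\sigma)$, where $w_\sigma\in U(n)$ is the permutation matrix of $\sigma$, and it permutes the $\vartheta_j$.

\begin{lem}\label{relations}
Let $w\in W$ and $x,y\in B$.
\begin{itemize}
\item[\rm(i)] $E_{ab}(x)w=0$ for $a\in I^+\cup I^0$ and $b\in I^-\cup I^0$.
\item[\rm(ii)] $E_{bj}(yx)w=E_{bj}(y)\vartheta_j(x)w$ for $j\in I^+$ and $b\in I^+\cup I^0$.
\item[\rm(iii)] $E_{kb}(xy)w=E_{kb}(y)\vartheta_k(x)w$ for $k\in I^-$ and $b\in I^-\cup I^0$.
\end{itemize}
In particular, $\vartheta_j$ is a unital *-homomorphism for $j\in I^+$, and a unital *-antihomomorphism for $j\in I^-$.
\end{lem}
\begin{proof}
(i) For $a\ne b$, the vector would have a weight of norm $p+q+2$. For distinct $a,b\in I^0$, it follows that $E_{aa}(x)-E_{bb}(x)=[E_{ab}(x),E_{ba}]$ vanishes on $W$. Summing over $I^0$ gives $|I^0|\,\|E_{aa}(x)|_W\|\le R\|x\|$. If $x$ is a projection, then $E_{aa}(x)$ has integer spectrum. Since $|I^0|>R$, it vanishes on $W$. Projections span a dense subspace of $B$.

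(ii) Let $a,b\in I^0$ be distinct. Then $E_{aj}(x)E_{bj}(y)w=0$, again because its weight has norm $p+q+2$. Applying $E_{ja}$ and using (i), we get
\[
0=\big(E_{jj}(x)-E_{aa}(x)\big)E_{bj}(y)w=E_{bj}(y)\vartheta_j(x)w-E_{bj}(yx)w.
\]
For $b\in I^+$ and $a\in I^0$, (i) gives $E_{bj}(y)=E_{ba}E_{aj}(y)$ on $W$. This reduces the claim to the previous case.

(iii) Apply (ii) to the Lie homomorphism $-\rho$ of $M^{\rm op}$. The last assertion is the case $b=j$ of (ii) and the case $b=k$ of (iii).
\end{proof}

\begin{lem}\label{generate}
Let $W_0\subseteq W$ be a subspace invariant under all $\vartheta_j(B)$ and $\pi(w_\sigma)$. Then the $\rho(M)$-module generated by $W_0$ has $\nu_{p,q}$-weight space $W_0$.
\end{lem}
\begin{proof}
Write $M=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$ for the block triangular decomposition with respect to the ordered blocks $I^+,I^0,I^-$. By Lemma \ref{relations}, $\mathfrak n^+$ annihilates $W$. Also, $\mathfrak n^-$ lowers the eigenvalues of $\rho(e_{I^+}-e_{I^-})$. By the Poincar\'e--Birkhoff--Witt theorem, it suffices to consider the $\mathfrak l$-module generated by $W_0$.

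Let $V$ be the module generated by $W_0$ under $\mathfrak k=\mathfrak{gl}_p(\C)\oplus\mathfrak{gl}_q(\C)\subseteq\mathfrak l$. Lemma \ref{relations} gives $\rho(\mathfrak l)W_0\subseteq V$. As $[\mathfrak k,\mathfrak l]\subseteq\mathfrak l$, the space $V$ is $\mathfrak l$-invariant.

The weights of $V$ have sum $p$ on $I^+$, sum $-q$ on $I^-$, and norm at most $p+q$. So they are non-negative on $I^+$ and non-positive on $I^-$. Hence $V$ embeds into a multiple of $(\C^p)^{\otimes p}\otimes(\overline{\C^q})^{\otimes q}$ as a representation of $U(p)\times U(q)$. There, the compression of a group element $g$ to the $\nu_{p,q}$-weight space agrees with the action of $\sum_{\sigma\in\Sigma}\big(\prod_jg_{\sigma(j)j}\big)w_\sigma$. This operator preserves $W_0$.
\end{proof}

\begin{prop}\label{bounded}
The subrepresentation generated by $W$ is a tensor representation of degree $(p,q)$. Consequently, every bounded representation of $U(M)$ is a direct sum of tensor representations. If it is continuous for the $\sigma$-strong topology of the von Neumann algebra $M$, the legs can be taken normal.
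\end{prop}
\begin{proof}
Define a representation of $\cD$ on $\cK=(\C^n)^{\otimes(p+q)}\otimes W$ by
\[
\theta_j(e_{ab}\otimes x)=e_{ab}^{(j)}\otimes\vartheta_j(x)\quad(j\in I^+),\qquad
\theta_k(e_{ab}\otimes x)=e_{ba}^{(k)}\otimes\vartheta_k(x)\quad(k\in I^-).
\]
Here $\sigma\in\Sigma$ permutes the factors $\C^n$ and acts by $\pi(w_\sigma)$ on $W$. By Lemma \ref{full}, the map
\[
\iota w=|\Sigma|^{1/2}s(\eps_1\otimes\dots\otimes\eps_{p+q}\otimes w)
\]
is an isometry of $W$ into the $\nu_{p,q}$-weight space of $z\cK$. It intertwines the actions of the elements $e_{jj}\otimes x$ and $w_\sigma$ in $\pi$ and $\gamma$.

The representation $\pi\oplus\gamma$ also satisfies $\|\rho\|\le R$ and has no weight of norm greater than $p+q$. We apply Lemma \ref{generate} to it and to the graph of $\iota$. This shows that $\iota$ intertwines the compressions of all products $\rho(x_1)\cdots\rho(x_l)$ to the two weight spaces. Therefore $\iota$ extends to an isometric intertwiner from the subrepresentation generated by $W$ into $z\cK$.

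The second assertion follows by Zorn's lemma. For the third, note that $\rho(h)=-i\log\pi(e^{ih})$ for small $h$. So $\rho$ is $\sigma$-strongly continuous on bounded sets of self-adjoint elements, and the $\vartheta_j$ are normal.
\end{proof}

\subsection{The Casimir operator and the group W*-algebra}
It remains to pass from small corners to the whole group. Let $M=M_l(B)$, and let $F\cong M_d(\C)$ be a unital subalgebra of $B$ with matrix units $f_{rr'}$. In a representation of $U(M)$, put
\[
C^F_{ab}=\frac1d\sum_{r,r'}\rho(e_{ab}\otimes f_{rr'})^*\rho(e_{ab}\otimes f_{rr'}).
\]
If the representation is not bounded, we define this operator on the finite vectors of the compact group $U(M_l(F))$ and take its closure. It is positive and self-adjoint.

For a Hilbert $B$-bimodule and a unital C*-subalgebra $N\subseteq B$, let $\Pi^N$ be the projection onto the vectors $v$ with $xv=vx$ for all $x\in N$. We call a net of matrix subalgebras $F$ \emph{exhausting} if $\dim F\to\infty$ and $\Pi^F\to\Pi^B$ strongly. Applying Lemma \ref{popa} to a direct sum, we see that any set of bimodules has a common exhausting net.

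\begin{lem}\label{casimir}
Consider a tensor representation of $U(M)$ of degree $(p,q)$, realized in $z\cK$. Take a net which is exhausting for the $B$-bimodules $(\cK,\theta_j,\theta_k)$, $j\in I^+$, $k\in I^-$. Then the $C^F_{ab}$ are uniformly bounded and converge strongly to operators $C_{ab}$ with
\[
\sum_{a,b=1}^lC_{ab}=l(p+q).
\]
Tensor representations of different degrees are disjoint.
\end{lem}
\begin{proof}
Insert $\rho=\sum_{I^+}\theta_j-\sum_{I^-}\theta_k$. For distinct legs $j,k$, the sum $\sum_{r,r'}\theta_j(f_{r'r})\theta_k(f_{rr'})$ is a unitary flip if the legs have the same sign. It equals $d\,\Pi^F_{jk}$ if they have opposite signs. Hence, up to an error of norm at most $(p+q)^2/d$,
\[
C^F_{ab}=\sum_{j\in I^+}\theta_j(e_{bb})+\sum_{k\in I^-}\theta_k(e_{aa})
-\sum_{j\in I^+,\,k\in I^-}\big(\theta_j(e_{ba})\theta_k(e_{ab})+\theta_j(e_{ab})\theta_k(e_{ba})\big)\Pi^F_{jk}.
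\]
This proves convergence. Since $\sum_{a,b}\theta_j(e_{ab})\theta_k(e_{ba})\Pi^B_{jk}=l\,\Pi_{jk}$, the limits add up to $l\big(p+q-2\sum\Pi_{jk}\big)$. On $z\cK$ this is $l(p+q)$.

Using a common net, we see that two tensor representations with a common non-zero subrepresentation have the same value of $p+q$. They also have the same value of $p-q=\rho(1)$.
\end{proof}

\begin{prop}\label{glue}
Every non-zero representation $(\pi,\cH)$ of $U(M)$ has a non-zero bounded subrepresentation.
\end{prop}
\begin{proof}
By Proposition \ref{local}, we may assume $M=M_n(B)$ and $\cH=\cH(e_J)$ for $|J|\le3$. For each such $J$, Proposition \ref{bounded} decomposes $\cH$ into tensor representations of $G_J\cong U(M_{|J|}(B))$. We call these the $J$-summands. Choose one net which is exhausting for all bimodules that occur.

If $a,b\in J$, every $J$-summand reduces $C^F_{ab}$. By Lemma \ref{casimir}, $C^F_{ab}$ converges in the strong resolvent sense to a positive self-adjoint operator $C_{ab}$. This limit does not depend on $J$, and it is the direct sum of its bounded restrictions to the $J$-summands. For any $J\subseteq\{1,\dots,n\}$, define closed quadratic forms with values in $[0,\infty]$ by
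\[
Q_J(v)=\sum_{a,b\in J}\|C_{ab}^{1/2}v\|^2,\qquad Q=Q_{\{1,\dots,n\}}.
\]
If $|J|\le3$, then $Q_J(v)=|J|(p+q)\|v\|^2$ on each $J$-summand of degree $(p,q)$. In particular, $Q_J$ is then $G_J$-invariant.

\emph{The form $Q$ is invariant.} Write
\[
Q=Q_{\{1,2\}}+Q_{\{3,\dots,n\}}+\sum_{c\ge3}R_c,
\]
where $R_c$ collects the terms with indices $1c$, $2c$, $c1$ and $c2$. The first form is $G_{\{1,2\}}$-invariant. So is the second, because $C^F_{ab}$ commutes with $\pi(G_{\{1,2\}})$ for $a,b\ge3$. On each $\{1,2,c\}$-summand, we have the identity of bounded forms
\[
R_c=Q_{\{1,2,c\}}-Q_{\{1,2\}}-Q_{\{c\}}.
\]
So $R_c$ is $G_{\{1,2\}}$-invariant on each such summand, hence on $\cH$. The same argument applies to every pair of indices. By Lemma \ref{chart}, $Q$ is $U(M)$-invariant.

\emph{The form $Q$ is finite on some non-zero vector.} The operator $C^F=\frac1n\sum_{a,b}C^F_{ab}$ is the normalized Casimir operator of $U(M_n(F))$. Fix a unit vector $v$. By Lemma \ref{heat}, there is a $t>0$ such that $v_F=e^{-tC^F/2}v$ satisfies $\|v_F-v\|\le\frac12$ for all $F$. Moreover,
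\[
\|(C^F_{ab})^{1/2}v_F\|^2\le n\langle v_F,C^Fv_F\rangle\le n/t.
\]
Along a subnet, $v_F$ converges weakly to some $w\ne0$. If $\xi$ lies in a finite sum of $\{a,b\}$-summands, then $(C^F_{ab})^{1/2}\xi\to C_{ab}^{1/2}\xi$ in norm. Thus $|\langle C_{ab}^{1/2}\xi,w\rangle|\le(n/t)^{1/2}\|\xi\|$. These $\xi$ form a core for $C_{ab}^{1/2}$, so $Q(w)<\infty$.

\emph{Conclusion.} On the closure of its domain, $Q$ is the form of a self-adjoint operator commuting with $\pi$. A suitable spectral subspace $\cH_1\ne0$ is invariant and satisfies $Q(v)\le r\|v\|^2$ for some $r$. Let $|J|=2$. Since different degrees are disjoint, $\cH_1$ lies in the sum of the $J$-summands with $2(p+q)\le r$. So each such $G_J$ acts norm continuously on $\cH_1$. By Lemma \ref{chart}, so does $U(M)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $M=A^{**}$. By Proposition \ref{bidual}, a representation of $G$ extends $\sigma$-strongly continuously to $U(M)$. By Propositions \ref{glue} and \ref{bounded} and Zorn's lemma, the extension is a direct sum of tensor representations with normal legs. Restricting normal legs to $A$ does not change the $\Pi_{jk}$. This proves the first assertion.

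Conversely, the legs of a tensor representation of $G$ extend normally to $M$, and $\gamma(U(M))\subseteq\gamma(G)''$. So different degrees are disjoint for $G$ as well. Hence $W^*(G)$ is the direct sum over $(p,q)$ of the algebras $\cM=z\gamma(G)''\subseteq z\cD^{**}z$. The central support of $z$ is $1$ by Lemma \ref{full}. It remains to prove that $\cM=z\cD^{**}z$.

Write $M=M_n(B)$ with $n=2(p+q)+2$, and put $f=\prod_j\theta_j(e_{jj})$. The projection onto the $\nu_{p,q}$-weight space of $\gamma$ is $\sum_\sigma\sigma f\sigma^{-1}$. By Lemma \ref{full}, its product with $z$ is $P=|\Sigma|\,sfs$. Thus $P\in\cM$.

The unitaries $\sigma\gamma(w_\sigma)$ commute with $f$. So $f\cD^{**}f$ is the weakly closed span of the elements
\[
\prod_j\theta_j(e_{jj}\otimes x_j)\,\sigma\gamma(w_\sigma)=\pm\prod_j\rho(e_{jj}\otimes x_j)\,f\,\sigma\gamma(w_\sigma),\qquad x_j\in B,\ \sigma\in\Sigma.
\]
Since $s$ commutes with $\gamma$ and $\sigma s=s$, it follows that $P\cD^{**}P\subseteq sf\cD^{**}fs\subseteq\cM$.

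By Proposition \ref{bounded}, any non-zero subrepresentation of $z\gamma$ contains a non-zero vector of some weight $\nu_{p',q'}$ which generates a tensor representation of degree $(p',q')$. By disjointness, $(p',q')=(p,q)$. So $P$ has central support $z$ in $\cM$. Choose partial isometries $v_k\in\cM$ with $v_k^*v_k\le P$ and $\sum_kv_kv_k^*=z$. Then every $x\in z\cD^{**}z$ equals $\sum_{k,k'}v_k(v_k^*xv_{k'})v_{k'}^*$, and so lies in $\cM$.
\end{proof}

\section{KMS states of unitary groups}\label{sec2}
Fix a flow $\alpha$ on $A$ and $\beta>0$. The flow acts on every leg of $\cT$, and on $\cD$ by fixing $\Sigma$. Its bidual fixes $z$. A \emph{KMS functional} is a non-negative multiple of a $\beta$-KMS state. Note that the $\beta$-KMS states of $A^{\rm op}$ are the $(-\beta)$-KMS states of $A$.

\subsection{Reduction to symmetric tensor powers}
We show that $z$ and $s$ agree in every KMS representation. This replaces $z\cD^{**}z$ by the fixed point algebra $\cT^\Sigma\cong s\cD s$.

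\begin{lem}\label{product}
The factorial KMS states of $\cT$ are the tensor products of factorial KMS states of its legs.
\end{lem}
\begin{proof}
Such products are factorial KMS states. Conversely, let $\Psi$ be a factorial KMS state. In its GNS-representation each leg generates a factor, so $\psi_j=\Psi\circ\theta_j$ is a factorial KMS state. Let $y\ge0$ lie in the algebra generated by the other legs. Then $x\mapsto\Psi(\theta_j(x)y)$ is a KMS functional dominated by $\|y\|\psi_j$. By (Q4) it equals $\Psi(y)\psi_j$.
\end{proof}

\begin{lem}\label{traceless}
If $\Psi$ is a KMS state of $\cD$, then the normal extension of $\pi_\Psi$ to $\cD^{**}$ annihilates $s-z$.
\end{lem}
\begin{proof}
Given $d$, use (Q2) to choose a unital finite-dimensional subalgebra $F=\bigoplus_rM_{d_r}(\C)$ of $A$ with all $d_r\ge d$. Then
\[
\Pi_{jk}\le\Pi^F_{jk}=\int_{U(F)}\theta_j(u)\theta_k(u^*)\,du\in\cT.
\]
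Consider a product state whose legs $j$ and $k$ have densities $(D_r)$ and $(D_r')$ on $F$. Its value on $\Pi^F_{jk}$ is $\sum_r\tr(D_rD'_r)/d_r\le1/d$. By Lemma \ref{product} and the Krein--Milman theorem, the same bound holds for every KMS state of $\cT$. Hence $\Psi(\Pi_{jk})=0$. The GNS-vector is separating, so $\pi_\Psi(\Pi_{jk})=0$ for all $j,k$.
\end{proof}

\begin{thm}\label{reduction}
The formula
\[
\varphi(u)=\sum_{p,q\ge0}\omega_{p,q}(\gamma_{p,q}(u))
\]
defines an affine bijection from the families of KMS functionals $\omega_{p,q}$ on $\cT_{p,q}^\Sigma$ with $\sum\omega_{p,q}(1)=1$ onto the $(\alpha,\beta)$-KMS states of $G$. One has $\pi_\varphi(G)''\cong\bigoplus_{p,q}\pi_{\omega_{p,q}}(\cT_{p,q}^\Sigma)''$.
\end{thm}
\begin{proof}
Every such family gives a KMS state, because the holomorphic extensions converge uniformly on the strip. By (Q5) and Lemma \ref{full}, $\omega_{p,q}(x)=\Psi(sx)$ for a unique KMS functional $\Psi$ on $\cD$. By Lemma \ref{traceless}, $s$ and $z$ agree in $\pi_\Psi$. So $\omega_{p,q}$ corresponds to a normal functional on $z\cD^{**}z$ with the same GNS von Neumann algebra. Theorem B now gives injectivity and the last assertion.

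Let $\varphi$ be a KMS state of $G$. Its vector state is a KMS state of $\pi_\varphi(G)''$ by \cite[Prop.~2.1.8]{Si23}. By Theorem B, $\varphi$ is a sum over $(p,q)$ of functions $u\mapsto\omega(z\gamma(u))$, where $\omega$ is a positive normal functional on $z\cD^{**}z$. The canonical homomorphism $z\cD^{**}z\to\pi_\varphi(G)''$ is equivariant, and its image is a central summand. Thus $\omega$ satisfies the KMS condition.

Since $z$ is invariant, $\alpha$ is a flow on $\cE=C^*(\cD,z)$. By Lemma \ref{full} and (Q5), $\omega|_{z\cE z}$ extends to a KMS functional $\Psi$ on $\cE$. Let $\Omega$ be its GNS-vector.

We claim that $\pi_\Psi$ extends from $\cE$ to a normal representation of $\cD^{**}$. The subrepresentation generated by $\pi_\Psi(z)\Omega$ does, since it is the GNS-representation of $x\mapsto\omega(zxz)$. A central projection of $\pi_\Psi(\cE)''$ vanishing on this subspace annihilates $\pi_\Psi(z)$, because $\Omega$ is separating. It is then zero, because $z$ is full. So this subrepresentation is quasi-equivalent to $\pi_\Psi$, which proves the claim.

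Now Lemma \ref{traceless}, applied to $\Psi|_\cD$, gives $\pi_\Psi(z)=\pi_\Psi(s)$. Therefore $\omega_{p,q}(x):=\Psi(sx)$ is a KMS functional on $\cT^\Sigma$ with $\omega_{p,q}(\gamma(u))=\omega(z\gamma(u))$.
\end{proof}

\subsection{Factorial KMS states}
\begin{proof}[Proof of Theorem A]
By Theorem \ref{reduction} and (Q4), the extremal KMS states of $G$ are the factorial ones. They are the functions $\omega\circ\gamma$, where $\omega$ is an extremal KMS state of one algebra $\cT_{p,q}^\Sigma$.

Write $\omega=\Psi(s\,\cdot)$ as above. By (Q5), $\Psi$ spans an extremal ray, so $\pi_\Psi(\cD)''$ is a factor. The $\Sigma$-invariant elements in the centre of $\pi_\Psi(\cT)''$ are therefore scalars. Hence this centre is finite-dimensional, and $\Sigma$ permutes its minimal projections transitively. The functional $\Psi$ is invariant under conjugation by $\Sigma$, because the flow fixes $\Sigma$. So $\Psi|_\cT$ is a multiple of the $\Sigma$-average of a factorial KMS state $\psi$ of $\cT$. On $\cT^\Sigma$ we obtain $\omega\le\Psi=\Psi(1)\psi$. By (Q4),
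\begin{equation}\label{eqcut}
\omega=\psi(c\,\cdot)/\psi(c)\quad\text{for a minimal central projection }c\in\pi_\psi(\cT^\Sigma)''.
\end{equation}
Conversely, every such pair $(\psi,c)$ defines a factorial KMS state of $\cT^\Sigma$.

By Lemma \ref{product}, after permuting the legs we have $\psi=\bigotimes_j\psi_j^{\otimes m_j}\otimes\bigotimes_k\chi_k^{\otimes n_k}$, with $\psi_j$ and $\chi_k$ as in the theorem. Its stabilizer is $\Sigma_\psi=\prod_jS_{m_j}\times\prod_kS_{n_k}$. The distinct translates of $\psi$ are disjoint by (Q4), so their central supports in $\cT^{**}$ are orthogonal. Hence a $\Sigma_\psi$-invariant element $x$ of the summand $\pi_\psi(\cT)''$ lifts to the element $\sum_{\sigma\in\Sigma/\Sigma_\psi}\sigma(x)$ of $(\cT^{**})^\Sigma=(\cT^\Sigma)^{**}$. Writing $S^m(N)=(N^{\bar\otimes m})^{S_m}$, we conclude that
\[
\pi_\psi(\cT^\Sigma)''=\big(\pi_\psi(\cT)''\big)^{\Sigma_\psi}
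=\overline{\bigotimes_j}\,S^{m_j}\big(\pi_{\psi_j}(A)''\big)\ \bar\otimes\ \overline{\bigotimes_k}\,S^{n_k}\big(\pi_{\chi_k}(A)''\big)^{\rm op}.
\]
By (Q6), choosing $c$ amounts to choosing a partition of $m_j$ or $n_k$ for each $\psi_j$ or $\chi_k$ of type I. Evaluating \eqref{eqcut} on $\gamma(u)$ gives the stated formula. The factor $\pi_\varphi(G)''$ is a tensor product of factors having the types of the $\psi_j$ and $\chi_k$, which determines its type.

Finally, $\varphi$ determines $(p,q)$ and $\omega$ by Theorem \ref{reduction}. States $\psi$ in different $\Sigma$-orbits are separated by a $\Sigma$-invariant central projection of $\cT^{**}$, so they remain disjoint on $\cT^\Sigma$. Thus $\omega$ determines the orbit of $\psi$, and then $c$.
\end{proof}

\section{Perspectives and open problems}\label{sec3}
\subsection{Extensions to $G^\flat$}\label{extension}
Let $\alpha^\flat_t$ be conjugation by $(1,t)$ in $G^\flat$. By \cite[Remark~2.3.3]{Si23}, semi-finite KMS states of $G$ extend to $(\alpha^\flat,\beta)$-KMS states of $G^\flat$. The converse, raised in \cite[Subsection~3.1]{Si23}, follows from classical theorems.

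Indeed, let $\pi$ be the GNS-representation of a KMS extension of $\varphi$. The modular group of $\pi(G^\flat)''$ is implemented by a continuous unitary group in this algebra, so the algebra is semi-finite \cite[Thm.~VIII.3.14]{Tak03}. The subalgebra $\pi(G)''\cong\pi_\varphi(G)''$ is invariant under the modular group. It is thus the range of a faithful normal conditional expectation \cite[Thm.~IX.4.2]{Tak03}, and hence semi-finite \cite{To59}. This proves consequence (iv) of the introduction.

For example, the gauge flow of the Cuntz algebra $\mathcal O_n$, $2\le n<\infty$, has exactly one KMS state $\psi$. It occurs at $\beta=\log n$ and is of type III \cite{OP78}. By Theorem A, the only KMS state of $U_0(\mathcal O_n)$ at $\beta\ne\log n$ is the constant function $1$. At $\beta=\log n$, the extremal KMS states are the powers $\psi^m$ with $m\ge0$. None of those with $m\ge1$ extends to $G^\flat$.

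\subsection{Algebras that are not of real rank zero}
Our proof does not cover general C*-algebras. Real rank zero enters only through (Q1) and (Q2), which supply short exponentials and many equivalent projections. For algebras such as the Jiang--Su algebra, the statements themselves must change, since determinants give further one-dimensional representations. We do not know whether Theorems A and B hold, up to such twists, for all unital C*-algebras without finite-dimensional representations. The main missing step is a substitute for Lemma \ref{fixed}.

\appendix
\section{Appendix}
\subsection{Results quoted from the literature}\label{quoted}
\begin{itemize}
\item[(Q1)] Corners of a C*-algebra of real rank zero have real rank zero \cite{BP91}. In a unital C*-algebra of real rank zero, the unitaries with finite spectrum are dense in the identity component of the unitary group \cite{Li93}.
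\item[(Q2)] A unital C*-algebra of real rank zero without finite-dimensional representations contains, unitally, a simple infinite-dimensional AF algebra \cite{ER06}. Hence it has unital finite-dimensional subalgebras whose simple summands all exceed any prescribed size.
\item[(Q3)] If $T$ is a bounded linear map from a C*-algebra to a Hilbert space, there is a state $\psi$ with $\|Th\|^2\le2\|T\|^2\psi(h^2)$ for all self-adjoint $h$. This is the Pisier--Haagerup inequality \cite{Ha85}.
\item[(Q4)] For a flow on a unital C*-algebra, the $\beta$-KMS states form a compact convex set. Its extreme points are the factorial KMS states, and distinct ones are disjoint. The GNS-vector of a KMS state $\psi$ is separating for the generated von Neumann algebra. The KMS functionals dominated by multiples of $\psi$ are the functionals $\psi(c\,\cdot)$, with $c\ge0$ in the centre of that algebra \cite[Section~5.3]{BR96}.
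\item[(Q5)] If $z$ is a full invariant projection for a flow on a unital C*-algebra $\cE$, then restriction is a bijection from the KMS functionals of $\cE$ onto those of $z\cE z$. This follows from \cite[Thm.~3.2]{LN04}, since densely defined weights on a unital algebra are bounded.
\item[(Q6)] If $N$ is a factor of type II or III, then $S^m(N)$ is a factor of the same type \cite{BN16}. If $\dim\cH=\infty$, Schur--Weyl duality gives $S^m(B(\cH))\cong\bigoplus_\lambda B(\mathbb S_\lambda\cH)$, where $\lambda$ runs through the partitions of $m$.
\item[(Q7)] In a unitary representation of a group, the projection of a vector onto the fixed vectors lies in the closed convex hull of its orbit (Alaoglu--Birkhoff).
\end{itemize}

\subsection{Averaging over matrix subalgebras}
The first lemma uses the method of enlarging finite-dimensional subalgebras from Popa's paper \cite{Po81}. The bimodule need not be normal.

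\begin{lem}\label{popa}
If $B$ is a von Neumann algebra without finite type I summand, then every Hilbert $B$-bimodule has an exhausting net.
\end{lem}
\begin{proof}
Matrix subalgebras can be enlarged indefinitely, and $\Pi^F$ decreases as $F$ grows. By passing to finite multiples of the bimodule, it suffices to show that $\eta=\inf_F\|\Pi^Fv\|$ vanishes whenever $\Pi^Bv=0$.

Choose $F$ such that $w=\Pi^Fv$ satisfies $\|w\|^2\le\eta^2+\eps^2$. Let $N=F'\cap B$, and let $F_1\subseteq N$ be a unital copy of $M_2(\C)$. Then
\[
\|w-\Pi^{F_1}w\|^2=\|w\|^2-\|\Pi^{F\vee F_1}v\|^2\le\eps^2.
\]
Hence $\|xw-wx\|\le2\eps$ for every contraction $x\in F_1$.

Write $N=M_2(N_1)$. For a unitary $u\in N_1$, the elements $e_{12}\otimes u$ and $e_{21}\otimes u$ are contractions in such copies $F_1$. Each of $e_{11}\otimes u$ and $e_{22}\otimes u$ is a product of two elements of this kind. Every contraction in $N_1$ is half a sum of four unitaries. It follows that $\|xw-wx\|\le24\eps$ for all contractions $x\in N$. By (Q7), $\|w-\Pi^Nw\|\le24\eps$. But $\Pi^Nw=\Pi^Bv=0$, so $\eta\le24\eps$.
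\end{proof}

\begin{lem}\label{heat}
Let $(\pi,\cH)$ be a representation of $G$ and $v\in\cH$. For a unital subalgebra $F\cong M_d(\C)$ of $A$, let $C=\frac1d\sum_{r,r'}\rho(f_{rr'})^*\rho(f_{rr'})$ be the normalized Casimir operator of $U(F)$. Then $e^{-tC/2}v\to v$ as $t\downarrow0$, uniformly in $F$ and $d$.
\end{lem}
\begin{proof}
Let $(h_k)$ be a Hilbert--Schmidt orthonormal basis of the hermitian $d\times d$ matrices, and let $b_k$ be independent standard Brownian motions. The equation
\[
dU_t=i\,d^{-1/2}\sum_kU_th_k\,db_k-\tfrac12U_t\,dt,\qquad U_0=1,
\]
defines Brownian motion on $U(d)$, and $e^{-tC/2}v=\mathbb E[\pi(U_t)v]$. Since $\pi$ is strongly continuous, it suffices to show that $\|U_t-1\|\to0$ in probability, uniformly in $d$.

Put $Y_t=e^{t/2}U_t-1$. For unit vectors $\xi,\zeta\in\C^d$, the process $\operatorname{Re}\langle\xi,Y_t\zeta\rangle$ is a continuous martingale with quadratic variation at most $(e^t-1)/d$. So it exceeds $r$ with probability at most $\exp\big(-r^2d/(2(e^t-1))\big)$. The unit sphere has a $\frac14$-net with at most $9^{2d}$ points, and $\|Y_t\|\le2\max\operatorname{Re}\langle\xi,Y_t\zeta\rangle$ over this net. Therefore
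\[
\mathbb P(\|Y_t\|>2r)\le\Big(9^4\exp\frac{-r^2}{2(e^t-1)}\Big)^d,
\]
which tends to $0$ as $t\downarrow0$, uniformly in $d$.
\end{proof}

\end{document}
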